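\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\def\AA{\mathbb{A}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}\def\EE{\mathbb{E}}
\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}\def\OO{\mathrm{O}}
\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}\def\Ad{\mathrm{Ad}}
\def\vol{\mathrm{vol}}\def\pr{\mathrm{pr}}\def\rk{\mathrm{rk}}
\def\Rr{\mathcal{R}}

\title[Symplectic periods in large corank]{Symplectic periods on inner forms of $\Sp_{2n}$: a local-global principle in large corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an inner form of $\Sp_{2n}$ over a number field, possibly anisotropic, and $H$ a standard subgroup which is an inner form of $\Sp_{2m}$. For $n$ large in terms of $m$ and the degree of the field, we show that every tempered cuspidal representation of $G$ has a non-zero period against every cuspidal representation of $H$, provided that an Archimedean integral of matrix coefficients is non-zero. Temperedness can be considerably weakened. For definite groups, one such representation of $G$ restricts onto all the automorphic forms of $H$ allowed by the branching law at infinity.
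\end{abstract}

\maketitle

\noindent Mathematics Subject Classification: 11F70, 22E55.

\noindent Keywords: Branching laws, Local-global principle, Quaternionic forms, Symplectic periods.

\section{Introduction}

\subsection{}
Let $k$ be a number field with ring of ad\`eles $\AA$, and let $D$ be a quaternion $k$-algebra, split or not. Let $V$ be a free right $D$-module of rank $n$ with a non-degenerate hermitian form. Its isometry group $G=\Sp(V)$ is an inner form of $\Sp_{2n}$, and all inner forms arise in this way. A non-degenerate submodule $V_0$ of rank $m$, with $1\le m<n$, defines a subgroup $H=\Sp(V_0)$. Given irreducible cuspidal representations $\pi$ of $G(\AA)$ and $\tau$ of $H(\AA)$, we consider the period
\begin{equation}\label{period}
\int_{H(k)\backslash H(\AA)}\phi(h)\psi(h)\,dh,\qquad \phi\in\pi,\ \psi\in\tau .
\end{equation}
For an anisotropic group, every automorphic representation counts as cuspidal.

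Symplectic periods have mostly been studied one step higher, for the symmetric pair $(\GL_n(D),\Sp_n(D))$. Following Verma \cite{Ve}, Matringe, S\'echerre, Stevens and Suzuki \cite{MSSS} determined its distinguished discrete series over $p$-adic fields with $p$ odd. They pass from a local invariant form to a global period by a theorem of Prasad and Schulze-Pillot \cite{PSP}, which provides \emph{some} distinguished automorphic representation. Deciding whether a \emph{given} automorphic representation has a period is a different problem. For spherical pairs there are usually obstructions besides local distinction: see \cite{Pr,AP,MOY}.

The subgroup $H$ of $G\times H$ is never spherical. The period \eqref{period} is therefore not expected to be an Euler product, and no $L$-value is known to govern it.

\begin{ques}\label{question}
Is the non-vanishing of \eqref{period} decided by local conditions?
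\end{ques}

The general results available leave one of the two representations free. The theorem of \cite{PSP} chooses $\pi$. The method of Burger--Sarnak \cite{BS}, as developed by Harris--Li \cite{HL} and Prasad \cite{Pr}, fixes $\pi$ and chooses $\tau$, with control at finitely many places. When $\tau$ is trivial, \eqref{period} is a Fourier coefficient of a theta lift of $\pi$, and the methods of Rallis \cite{Ra} apply. For split general linear groups, periods of corank two have been studied through Whittaker expansions by Jana--Nunes \cite{JN} and Miao \cite{Mi}. An anisotropic $G$ has no Fourier expansion of any kind.

\subsection{}
We answer Question \ref{question} when the corank $n-m$ is large. Say that $\pi$ is \emph{$r$-tempered} if $\pi_v^{\otimes r}$ is tempered at every place $v$. Thus $1$-tempered means tempered, and $\pi$ is $r$-tempered if its local matrix coefficients are in $L^{2r}$.

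\begin{theo}\label{main}
There is a constant $C$, depending only on $m$ and $[k:\QQ]$, with the following property. Let $\pi$ be an $r$-tempered cuspidal representation of $G(\AA)$, with $n\ge Cr$, and let $\tau$ be any cuspidal representation of $H(\AA)$. Suppose that the absolutely convergent integral
\begin{equation}\label{arch}
\int_{H_\infty}\langle\pi_\infty(h)x,x'\rangle\,\langle\tau_\infty(h)y,y'\rangle\,dh
\end{equation}
is non-zero for some smooth vectors $x,x',y,y'$. Then the period \eqref{period} is not identically zero.
\end{theo}

There is no global condition, and no distinction is required at finite places. The constant does not depend on $D$, on the hermitian form, or on the levels and weights of $\pi$ and $\tau$. When $H_\infty$ is compact, the condition on \eqref{arch} is also necessary, and we obtain the whole branching law.

\begin{coro}\label{cor}
Let $\pi$ be $r$-tempered and cuspidal, with $n\ge Cr$.
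\begin{enumerate}
\item If $H_\infty$ is compact, the period \eqref{period} is non-zero if and only if $\tau_\infty^\vee$ occurs in $\pi_\infty$.
\item If $G_\infty$ is compact, restriction of functions maps $\pi$ onto the space of all automorphic forms on $H(\AA)$ whose $H_\infty$-types occur in $\pi_\infty$.
\end{enumerate}
\end{coro}

For instance, if $G_\infty$ is compact and $\pi_\infty$ is trivial, every locally constant function on $H(k)\backslash H(\AA_f)$ is the restriction of a form in the single representation $\pi$.

\subsection{}
The proof has the shape of the circle method. We insert a group $L=\Sp(V_1)$ between $H$ and $G$, much larger than the first and much smaller than the second. We choose $s$ primes of size $P$, where $s$ is large but fixed and $P\to\infty$. At the level given by these primes, we build a form $F$ whose restriction to $L$ is sharply concentrated at the identity.

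We then integrate $F$ against $\psi$ over many translates of the orbit of $H$, all passing through the identity. The major arcs consist of the points represented by an ad\`ele of small height. There $F$ is close to a matrix coefficient (Section \ref{equi}), and we get an integral of Ichino--Ikeda type \cite{II}, which is non-zero (Section \ref{local}). The minor arcs of different translates are disjoint at our level. Since $F$ has small $L^2$-norm on $L$, it is negligible on one of them (Section \ref{proof}).

\subsection{}
The main difficulty is to make $F$ concentrated. For this we need cancellation in averages of the form
\[
\EE_\gamma\,\langle \Rr(\gamma^{-1}x\gamma)\xi,\xi\rangle ,
\]
where $\Rr$ is a representation of $\prod_{i\le s}\Sp_{2n}(\FF_{p_i})$. The element $\gamma\in G(k)$ must have denominator far smaller than the modulus $P^s$, so it cannot be equidistributed. Proposition \ref{key}, proved in Section \ref{nof}, saves an arbitrary power of $P$ with denominators $O(P^{12})$, whatever the value of $s$.

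The primes are removed one at a time by the Cauchy--Schwarz inequality. This is a non-commutative version of the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}. We arrange it as in the multiparty argument of Babai--Nisan--Szegedy \cite{BNS} (see also \cite{GV}).

\subsection{}
We end with the limits of the result. Some decay assumption is necessary, as the trivial representation of an anisotropic $G$ shows. Our constant $C$ is exponential in a polynomial in $m$ and $[k:\QQ]$, and we say nothing about small corank. When $H_\infty$ is not compact, we do not prove that the condition on \eqref{arch} is necessary.

\section{Hermitian modules and their isometry groups}

\subsection{}
Put $\delta=[k:\QQ]$ and $[G]=G(k)\backslash G(\AA)$, with its invariant probability measure. A cuspidal representation is an irreducible subrepresentation of the cuspidal part of $L^2([G])$, and we work with its smooth vectors. These are bounded and rapidly decreasing, together with their derivatives. Adjoints with respect to the hermitian form are written $Y^*$. The \emph{rank} of a $D$-linear endomorphism is its rank as a matrix once $D$ has been split.

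Fix an orthogonal basis of $V$ containing a basis of $V_0$, and a maximal order of $D$. They define a lattice in $V$. At a finite place $v$, let $q_v$ be the cardinality of the residue field and $\|\cdot\|_v$ the operator norm for this lattice. Let $K_v$ be the stabilizer of the lattice in $G_v=G(k_v)$, and $K_v(j)$ its principal congruence subgroups. At an infinite place, $\|\cdot\|_v$ is a Euclidean operator norm raised to the power $[k_v:\mathbb R]$. For a rational or adelic linear map $Y$, set
\[
\|Y\|=\prod_v\max(1,\|Y_v\|_v).
\]

Throughout, $S$ is a finite set of places containing those above $2$ and $\infty$. We enlarge it a finite number of times, so that $\pi$, $\tau$ and all the fixed data have good reduction outside $S$. For $v\notin S$ we thus have $G_v=\Sp_{2n}(k_v)$, with $K_v$ hyperspecial, and we give volume $1$ to $H_v\cap K_v$. We write $G_S=\prod_{v\in S}G_v$ and $K^S=\prod_{v\notin S}K_v$, and similarly for other sets of places. Implied constants may depend on all the fixed data, but never on the large parameter $P$.

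\subsection{}
If $D^T\subseteq V$ is spanned by $T$ orthogonal vectors of the same non-zero length, the orthogonal group $\OO_T(\QQ)$ of the sum of $T$ squares embeds in $G(k)$. We call such a submodule \emph{standard}.

\begin{lemm}\label{position}
Let $U\subseteq V$ be non-degenerate of rank $\ell$, let $\iota:U\to D^T$ be $D$-linear, and assume $n\ge \ell+2T$. There is a standard $D^T\subseteq V$ such that the orthogonal projection $U\to D^T$ is $\iota$ composed with an automorphism of $U$. Moreover, $U$ and $D^T$ lie in a non-degenerate submodule of rank $\ell+T$.
\end{lemm}

\begin{proof}
At each real place where $D$ ramifies, one sign occurs at least $T$ times in the signature of $U^\perp$. Choose $\alpha\in k^\times$ with these signs. Applying the Hasse--Minkowski theorem repeatedly to the quadratic form $x\mapsto(x,x)$, we find $T$ orthogonal vectors of length $\alpha$ in $U^\perp$. On $U\oplus D^T$, put $N=\iota-\iota^*$ and $g=(1+aN)(1-aN)^{-1}$ for a general $a\in k$. The block of $g$ from $U$ to $D^T$ is $2a\iota(1+a^2\iota^*\iota)^{-1}$. The submodule $g^{-1}D^T$ has the required properties.
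\end{proof}

\subsection{}\label{twist}
The scalar matrices $d\in D^\times$ normalize $G$ and $H$.

\begin{lemm}\label{primes}
Fix $s\ge2$. For $P$ large, there are a set $Q$ of $s$ places outside $S$, whose residue fields are $\FF_{p_1},\dots,\FF_{p_s}$ for distinct primes $p_i\in[P,2P]$, and an element $d\in D^\times$ such that:
\begin{enumerate}
\item modulo the centre, $d$ is bounded at $S$ and is a unit outside $S\cup Q$;
\item for $v\in Q$ above $p$, the group $J_v=dK_vd^{-1}$ is the stabilizer of the inverse image in $\ZZ_p^{2n}$ of a Lagrangian subspace of $\FF_p^{2n}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Fix a quadratic field $E\subseteq D$, and choose the places of $Q$ to be split in $E$. The torus $\mathsf T=E^\times/k^\times$ is anisotropic, so $\mathsf T(\AA)=\mathsf T(k)\Omega$ with $\Omega$ compact. We may assume that $\Omega$ consists of units outside $S$. Decompose in this way the ad\`ele equal to $(p,1)$ at each $v\in Q$ and to $1$ elsewhere, and let $d$ be its rational part.
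\end{proof}

Note that $J_v$ contains $K_v(1)$. For a function $f$ on $[G]$ or $[H]$, put $f^d(x)=f(d^{-1}xd)$. This defines cuspidal representations $\pi^d$ and $\tau^d$. The period is non-zero on $\pi\otimes\tau$ if and only if it is non-zero on $\pi^d\otimes\tau^d$.

\section{Local integrals of matrix coefficients}\label{local}

From now on $\pi$ is $r$-tempered. We put $A=n/(5r)$, and assume that $A$ is large in terms of $m$.

\subsection{}
Smooth matrix coefficients of a tempered representation are bounded by a multiple of Harish-Chandra's function $\Xi_v$, and by $\Xi_v$ itself for spherical unit vectors \cite{CHH,Su}. Half the sum of the positive roots of $\Sp_{2n}$ is $(n,\dots,1)$, so $\Xi_v(g)\ll\|g\|_v^{-n/2}$. By Macdonald's formula, the constant is uniform for $v\notin S$. We apply this to $\pi_v^{\otimes r}$ and enlarge $S$. Writing $\omega_v$ for the spherical function of $\pi_v$, we get
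\begin{equation}\label{decay}
\langle\pi_v(g)x,x'\rangle\ll\|g\|_v^{-A}\quad(v\in S),\qquad |\omega_v(g)|\le\|g\|_v^{-A}\quad(v\notin S).
\end{equation}
This makes all the local integrals below absolutely convergent.

\begin{lemm}\label{unram}
Let $v\notin S$ and $g\in G_v$, and put $H_g=H_v\cap gK_vg^{-1}$.
\begin{enumerate}
\item One has $\int_{H_v\smallsetminus H_g}|\omega_v(g^{-1}hg)|\,\|g^{-1}hg\|_v\,dh\le 2q_v^{-3}\vol(H_g)$.
\item If $g^{-1}$ does not decrease the norm of any vector of $V_{0,v}$, then $H_g\subseteq K_v$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\mathfrak o$ be the order of those $Y\in\End_D(V_{0,v})$, extended by zero on $V_0^\perp$, with $\|g^{-1}Yg\|_v\le1$. Let $\varpi$ be a uniformizer. Then $\|g^{-1}hg\|_v\le q_v^j$ means that $h-1\in\varpi^{-j}\mathfrak o$. Two such elements which are congruent modulo $\varpi^j\mathfrak o$ lie in the same $H_g$-coset. There are thus at most $q_v^{8m^2j}$ cosets, and (1) follows from \eqref{decay}.

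For (2), let $Y\in\mathfrak o$. Both $Yg$ and $Y^*$ take values in $V_{0,v}$, so
\[
1\ge\|g^{-1}Yg\|_v\ge\|Yg\|_v=\|g^{-1}Y^*\|_v\ge\|Y\|_v.\qedhere
\]
\end{proof}

\subsection{}
The next lemma shows that finite places give no obstruction. The use of a Heisenberg group comes from Howe's theory of rank \cite{Ho}.

\begin{lemm}\label{finite}
Let $v$ be a finite place, and $f$ a bounded locally constant function on $H_v$ with $f(1)\neq0$. There are $x,x'\in\pi_v$ such that $\int_{H_v}\langle\pi_v(h)x,x'\rangle f(h)\,dh\ne0$.
\end{lemm}

\begin{proof}
Choose in $V_{0,v}^\perp$ two free isotropic submodules $U,U'$ of rank $2m+3$ in duality. Let $N$ be the unipotent radical of the stabilizer of $U$ in $\Sp(U\oplus V_{0,v}\oplus U')$. Its centre $Z$ commutes with $H_v$, and $N/Z=\Hom_D(V_{0,v},U)$. The characters $\beta$ of $Z$ correspond to the skew-hermitian forms on $U$. Set
\[
\langle x,x'\rangle_\beta=\int_Z\langle\pi_v(z)x,x'\rangle\overline{\beta(z)}\,dz .
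\]
This is continuous in $\beta$. By injectivity of the Fourier transform, it is a non-zero form for some non-degenerate $\beta$. By Fubini's theorem, it suffices to prove the lemma with $\langle\ ,\ \rangle_\beta$ in place of $\langle\ ,\ \rangle$.

An anisotropic skew-hermitian form over $D_v$ has rank at most $3$. So $U$ contains two free $\beta$-isotropic submodules $U_1,U_2$ of rank $m$ in duality. The inverse image $N_1$ of $\Hom_D(V_{0,v},U_1\oplus U_2)$ acts on the $(Z,\beta)$-coinvariants of $\pi_v$ through a Heisenberg group. By the Stone--von Neumann theorem (\cite{MVW} Chapter 2), these coinvariants are
\[
C_c^\infty(\mathcal X)\otimes M,\qquad \mathcal X=\Hom_D(V_{0,v},U_1),
\]
with $N_1$ acting irreducibly on the first factor and trivially on $M$. The group $H_v$ preserves the polarization. It therefore acts by its linear action on $\mathcal X$, tensored with a smooth action on $M$.

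Being $N_1$-invariant, $\langle\ ,\ \rangle_\beta$ is the product of the $L^2$ pairing and a non-zero form $(\ ,\ )$ on $M$. Choose $e,e'\in M$ with $(e,e')=1$, and a compact open neighbourhood $\mathcal O$ of an isomorphism in $\mathcal X$. For the vectors $1_{\mathcal O}\otimes e$ and $1_{\mathcal O}\otimes e'$, the integral is
\[
\int_{H_v}\vol(h\mathcal O\cap\mathcal O)\,(he,e')f(h)\,dh .
\]
As $\mathcal O$ shrinks, the support of the first factor shrinks to $1$. The integral is then a positive multiple of $f(1)$.
\end{proof}

\begin{prop}\label{vectors}
Suppose that \eqref{arch} is not identically zero. For $S$ large enough, there are $\phi_0,\phi_0'\in\pi$ and $\psi\in\tau$, unramified outside $S$, such that
\[
I(\phi_0,\phi_0'):=\int_{H_S}\langle\pi(h)\phi_0,\phi_0'\rangle\,\psi(h)\,dh=1 .
\]
\end{prop}

\begin{proof}
For suitable $x,x'\in\pi_\infty$ and $\psi\in\tau$, the continuous function
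\[
y\mapsto\int_{H_\infty}\langle\pi_\infty(h)x,x'\rangle\psi(yh)\,dh
\]
on $[H]$ is non-zero, since its inner products with $\tau$ give \eqref{arch}. Translating $x'$ by $H_\infty$ and $\psi$ by $H(\AA_f)$, we may assume that it is non-zero at $y=1$. Enlarge $S$ so that $\psi$ is unramified outside $S$, and apply Lemma \ref{finite} at each finite place of $S$ in turn.
\end{proof}

\section{An equidistribution estimate}\label{equi}

\subsection{}
Let $Q$ and $d$ be as in Lemma \ref{primes}. Let $\phi,\phi'\in\pi$ be translates of two fixed $K^S$-invariant vectors by bounded elements of $G_S$. Define a form in $\pi^d$ by
\begin{equation}\label{Phi}
\Phi(y)=\int_{K_Q}\phi^d(y\kappa)\,\overline{\phi'^d(\kappa)}\,d\kappa,\qquad y\in G(\AA),
\end{equation}
where $K_Q$ has volume $1$. Set
\[
Q(y)=\{v\in Q\ |\ y_v\notin K_v(1)\},\qquad |y|=\|y\|\prod_{v\in Q(y)}q_v .
\]

\begin{prop}\label{short}
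There is an absolute constant $c\in(0,1/2]$ with the following property. Let $1\le\rho\le n/5$. Suppose that $\rk(y_v-1)\le\rho$ for all $v$, and that $|y|\le P^{cs/\rho}$. Then
\[
\Phi(y)=\begin{cases}\langle\pi(d^{-1}yd)\phi,\phi'\rangle+O(P^{-A})&\text{if $Q(y)$ is empty,}\\ O(P^{-A})&\text{otherwise.}\end{cases}
\]
\end{prop}

The proof follows the pattern of equidistribution of Hecke points \cite{COU}. What matters here is that the admissible range of $|y|$ does not shrink as $n$ grows.

\subsection{}
Put $\Sigma=Q\smallsetminus Q(y)$, which has at least $s/2$ elements. We may assume that $y_\Sigma=1$. Consider the $J_\Sigma$-invariant function
\[
f(x)=\int_{K_{Q(y)}}\phi^d(xy\kappa)\,\overline{\phi'^d(x\kappa)}\,d\kappa
\]
on $[G]$. Writing $E_K$ for the average over a compact group $K$, we have $\Phi(y)=E_{K_\Sigma}f(1)$.

By strong approximation, the orthogonal complement $L^2_0$ of the constants in $L^2([G])$ has no $G_v$-invariant vector, for $v\in Q$. Let $g$ lie in the double $K_v$-coset of the diagonal element with $i$ entries $p$, as many entries $p^{-1}$, and all others $1$. We apply \cite{Oh} Theorem 1.1 to the long roots. It bounds by $(2q_v^{-1/2})^i$ the coefficient at $g$ of any two $K_v$-fixed unit vectors of $L^2_0$.

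A random element of $J_v$ lies in this coset with the probability that two random Lagrangians meet in dimension $n-i$. This probability is $\ll q_v^{-(n-i)(n-i+1)/2}$. So, on $L_0^2$, we have $\|E_{K_v}E_{J_v}\|^2=\|E_{K_v}E_{J_v}E_{K_v}\|\ll q_v^{-n/2}$. Therefore
\begin{equation}\label{gap}
\Big\|E_{K_\Sigma}f-\int_{[G]}f\Big\|_2\ll P^{-sn/8}\|f\|_2 ,
\end{equation}
and the same holds for the derivatives of $f$.

\subsection{}
We turn \eqref{gap} into a pointwise bound. At a finite place $v\notin\Sigma$, the function $f$ is invariant under the stabilizer of the coset $y_vK_v(j)$ for conjugation by $K_v$. Here $j=1$ on $Q(y)$, $j$ is bounded on $S$, and $j=0$ elsewhere. Up to a fixed scalar, each conjugate of $y_v-1$ is a product of two integral matrices over $k_v$, of sizes $4n\times2\rho$ and $2\rho\times4n$. Its coset is determined by these matrices modulo an ideal of norm $\asymp q_v^j\|y\|_v^2$, with equality outside $S$. Hence $E_{K_\Sigma}f$ is invariant under a subgroup of $\prod_{v<\infty}K_v$ of index $\ll|y|^{O(\rho n)}$, with an absolute constant in the exponent.

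On the Lie algebra of $G_\infty$, use the Euclidean norm whose square is $|Y|^2+|\Ad(y^{-1})Y|^2$. In an orthonormal basis, the structure constants are bounded independently of $y$. So are the iterated derivatives of $f$ of any given order. In exponential coordinates, Sobolev's inequality on a ball of small fixed radius thus holds with a uniform constant. Since $\Ad(y_v)-1$ has rank $O(\rho n)$, this ball has Haar measure $\gg|y|^{-O(\rho n)}$.

The product of this ball with the open subgroup above maps to $[G]$ with bounded multiplicity. For $c$ small enough, we obtain
\[
\Phi(y)-\int_{[G]}f\ll|y|^{O(\rho n)}P^{-sn/8}\ll P^{-sn/10}\le P^{-A}.
\]

\subsection{}
It remains to evaluate
\[
\int_{[G]}f=\int_{K_{Q(y)}}\langle\pi(d^{-1}\kappa^{-1}y\kappa d)\phi,\phi'\rangle\,d\kappa .
\]
There is nothing to do if $Q(y)$ is empty, so let $v\in Q(y)$. By \eqref{decay}, the integrand is $O(P^{-A})$ unless $y_v\in\kappa_vJ_v\kappa_v^{-1}$.

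Let $Y\neq0$ be the reduction of $p^j(y_v-1)$, where $j\ge0$ is minimal for this matrix to be integral. If $y_v\in\kappa_vJ_v\kappa_v^{-1}$, then $Y$ preserves the corresponding Lagrangian, which is uniformly distributed. This Lagrangian then either lies in the kernel of $Y$ or meets its image non-trivially. The probability of this is at most $2q_v^{\rho-n}\ll P^{-A}$. Proposition \ref{short} follows. \qed

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{}
We use the following statement, whose proof occupies Section \ref{nof}. For $Q$ as in Lemma \ref{primes}, put $\overline G=K_Q/K_Q(1)=\prod_iG(\FF_{p_i})$. Call $z\in\overline G$ \emph{small} if it is non-trivial, lies in a single factor, and satisfies $\rk(z-1)\le8$.

\begin{prop}\label{key}
Given $\ell\ge1$, $s\ge2$ and $B\ge1$, there are $n_0$ and $B'$, depending only on these, with the following property. Assume $n\ge n_0$, and let $L=\Sp(V_1)$ with $V_1\subseteq V$ non-degenerate of rank $\ell$. Let $S$ be large enough, and fix a prime number $q$ lying below no place of $S$. For all large $P$, there is a random element $\gamma$ of $G(k)$, taking finitely many values, such that:
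\begin{enumerate}
\item $\gamma_S$ lies in a compact set independent of $q$ and $P$, and $R_0\gamma$ is integral outside $S$ for a power $R_0\ll P^{12}$ of $q$;
\item if $\xi$ is a vector of norm $O(1)$ in a unitary representation $\Rr$ of $\overline G$, and $\langle\Rr(z)\xi,\xi\rangle\ll P^{-B'}$ for all small $z$, then
\[
\EE\,\langle\Rr(\gamma^{-1}x\gamma)\xi,\xi\rangle\ll P^{-B}
\]
for all $x\ne1$ in $\overline L=\prod_iL(\FF_{p_i})$.
\end{enumerate}
\end{prop}

\subsection{}\label{param}
We choose the parameters in the following order. First put
\[
\varepsilon=\frac{c}{400m^2\delta},\qquad t=6+\Big\lceil\frac{4\dim H+2}{\varepsilon}\Big\rceil,\qquad \ell=m+mt .
\]
Let $\mathbf e_1$ be the first basis vector of $\QQ^t$. Apply Lemma \ref{position} to an isomorphism from $V_0$ onto $D^m\otimes\mathbf e_1\subseteq D^m\otimes\QQ^t$. We get a module $V_1$ of rank $\ell$ containing $V_0$ and a standard $D^m\otimes\QQ^t$. Put $L=\Sp(V_1)$, so that $\OO_t(\QQ)\subseteq L(k)$.

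Next, fix $s\ge\max(13/\varepsilon,25\delta\dim L)$ and put $B=s\dim L$. Choose $C$ so large that $n\ge Cr$ implies $n\ge n_0$, $A\ge B'$, $A>2s\dim H$, and the lower bounds on $n$ and $A$ used so far. It depends only on $m$ and $\delta$.

Now fix $S$, and $\phi_0,\phi_0',\psi$ as in Proposition \ref{vectors}. Fix a compact neighbourhood $\mathcal U$ of $1$ in $G_S$ such that
\[
|I(\pi(u)\phi_0,\pi(u)\phi_0')-1|\le1/4\qquad\text{for all }u\in\mathcal U .
\]
Fix a prime $q$, large in terms of these data. Finally, let $P\to\infty$. Let $R$ be the largest power of $q$ not exceeding $P^{\varepsilon s}$, and put $X=R^{80m\delta}$. We have
\begin{equation}\label{sizes}
R\ge\max(P,R_0),\qquad X\le P^{cs/(5m)} .
\end{equation}

\subsection{}
Consider the unit vectors $\mathbf e=R^{-1}(0,1,x_3,\dots,x_t)$ with $x_i\in\ZZ$. By the four squares theorem there are $\gg R^{t-6}$ of them. Let $\Lambda\subseteq L(k)$ be the set of reflections $\lambda$ exchanging $\mathbf e_1$ with such an $\mathbf e$. Each $\lambda$ is bounded at $S$, and $R^2\lambda$ is integral outside $S$. Projecting to $D^m\otimes\QQ^t$ shows that:
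\begin{itemize}
\item $\lambda V_0\cap\lambda'V_0=0$ for $\lambda\ne\lambda'$;
\item at a place $v$ above $q$, the element $\lambda=\lambda^{-1}$ multiplies norms on $V_{0,v}$ by at least $|R|_v^{-1}$.
\end{itemize}

Let $\gamma$ be given by Proposition \ref{key}. By the pigeonhole principle, we may replace $\Lambda$ by a subset of proportion $\gg1$, and find an event $\mathcal E$ of probability $\gg1$ and a bounded $g_*\in G_S$, such that
\[
(d^{-1}\lambda\gamma d)_S\in\mathcal Ug_*\qquad\text{for }\lambda\in\Lambda\text{ and }\gamma\in\mathcal E .
\]
Define $\Phi$ by \eqref{Phi}, with $\phi=\pi(g_*^{-1})\phi_0$ and $\phi'=\pi(g_*^{-1})\phi_0'$. Our test form in $\pi^d$ is
\[
F(y)=\EE\,\big[1_{\mathcal E}(\gamma)\,\Phi(y\gamma)\big].
\]
It is bounded, and invariant under $K_Q(1)$.

\begin{lemm}\label{bessel}
Uniformly in $y\in G(\AA)$, one has $\sum_{x\in\overline L}|F(yx)|^2\ll1$. The same holds for any fixed derivative of $F$.
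\end{lemm}

\begin{proof}
Let $\Rr$ be the left regular representation of $\overline G$, and $\xi$ the restriction of $\phi'^d$ to $K_Q$. A small $z$ acts trivially on the orthogonal of a non-degenerate subspace of dimension at most $16$. It thus has a lift to $K_Q$ with $\rk(z-1)\le16$ and $|z|\le2P$. Proposition \ref{short}, applied to the pair $(\phi',\phi')$, gives $\langle\Rr(z)\xi,\xi\rangle\ll P^{-A}$. So Proposition \ref{key}(2) applies to $\xi$.

Regard $\xi_x=\Rr(\gamma^{-1}x\gamma)\xi$ as a function of $(\gamma,\kappa)$. Since $|\overline L|\ll P^B$, the Gram matrix of the $\xi_x$ has bounded absolute row sums, hence bounded operator norm. A change of variable shows that $F(yx)$ is the inner product of the bounded function $1_{\mathcal E}(\gamma)\phi^d(y\gamma\kappa)$ with $\xi_x$. This gives the bound. The argument applies to derivatives as well, because $\gamma_\infty$ is bounded.
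\end{proof}

\subsection{}
Put $\mathcal Y=\{y\in H(\AA)\ |\ |y|\le X\}$. This set injects in $[H]$. Indeed, suppose that $y'y^{-1}$ is rational and non-trivial, with $y,y'\in\mathcal Y$. The product formula for a non-zero entry of $y'y^{-1}-1$ gives $1\ll X^2P^{-s}$, which contradicts \eqref{sizes}.

\begin{lemm}\label{major}
For all $\lambda\in\Lambda$, one has $\big|\int_{\mathcal Y}F(y\lambda)\psi^d(y)\,dy\big|\gg P^{-2s\dim H}$.
\end{lemm}

\begin{proof}
Put $g=\lambda\gamma$. It lies in $K_v$ for $v\in Q$, and $\|g\|\ll R^{3\delta}$. We have $\Phi(yg)=\Phi(g^{-1}yg)$ and $|g^{-1}yg|\le X^2$. By \eqref{sizes}, Proposition \ref{short} applies with $\rho=2m$. Up to $O(P^{-A})$, the integral is therefore
\[
\vol(H_Q\cap K_Q(1))\ \EE\Big[1_{\mathcal E}(\gamma)\int\langle\pi(d^{-1}g^{-1}ygd)\phi,\phi'\rangle\,\psi(d^{-1}yd)\,dy\Big],
\]
where $y$ now runs over the elements of $H(\AA^Q)$ with $\|y\|\le X$.

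Substitute $h=d^{-1}yd$, and put $g'=d^{-1}gd$. Let $H'$ be the product of the groups $H_{g'}$ of Lemma \ref{unram} over the places above $q$. Since $R\ge R_0$, part (2) of that lemma shows that $H'$ fixes $\psi$. Also $\vol(H')\ge R^{-6\delta\dim H}$, because $H'$ contains the congruence subgroup of level $R^6$.

By \eqref{decay} and part (1), the integral over all of $H(\AA^Q)$, taken in absolute value and with the extra weight $\|g'^{-1}hg'\|$, is $\ll\vol(H')$. This weight is $\gg XR^{-6\delta}$ when $\|y\|>X$. Dropping the condition $\|y\|\le X$ thus costs $o(\vol(H'))$.

At a place $v\notin S\cup Q$ not above $q$, integration against $\omega_v$ multiplies $\psi$ by a scalar $a_v$ with $|a_v-1|\le2q_v^{-3}$. The product $a$ of these scalars does not depend on $\gamma$, and $|a|\gg1$. The complete integral equals
\[
a\,\vol(H')\,\big(I(\pi(u)\phi_0,\pi(u)\phi_0')+O(q^{-3})\big)
\]
for some $u\in\mathcal U$, with an implied constant independent of $q$. As $q$ is large, the last factor has real part at least $1/2$. So there is no cancellation in the expectation. The result follows from $\vol(H_Q\cap K_Q(1))\gg P^{-s\dim H}$, $R^{6\delta}\le P^s$ and $A>2s\dim H$.
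\end{proof}

\subsection{}
Fix a Siegel set of $H(\AA)$ covering $[H]$; we may assume that $S$ was chosen so that it is integral outside $S$. Let $\mathfrak m$ be the set of its elements $h$ with $\|h\|\le P$ and $h\notin H(k)\mathcal Y$. Since $\psi$ decreases rapidly, $\psi^d$ is smaller than any power of $P^{-1}$ outside the images of $\mathcal Y$ and $\mathfrak m$.

\begin{lemm}\label{minor}
There is a $\lambda\in\Lambda$ such that $F(h\lambda)\ll P^{-2s\dim H-s/2}$ for all $h\in\mathfrak m$.
\end{lemm}

\begin{proof}
The form $F$ is invariant under a subgroup $K'$ of $\prod_v(L_v\cap K_v)$, the product being over finite $v\notin Q$, of index $\ll R_0^{2\delta\dim L}$. Fix a compact neighbourhood $\mathcal B$ of $1$ in $L_\infty$. By reduction theory (\cite{MW} I.2.1, I.2.2), the image in $[L]$ of the elements of height $P^{O(1)}$ is covered by $O((\log P)^\ell)$ translates of a fixed compact set. Hence the image of $\mathfrak m\Lambda$ is covered by the \emph{cells}
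\[
L(k)\,yx\,\mathcal BK'(L_Q\cap K_Q(1)),
\]
where $x$ runs over $\overline L$ and $y$ takes $O(P^{25\delta\dim L})$ values. By Lemma \ref{bessel} and Sobolev's inequality,
\begin{equation}\label{cells}
\sum_{\text{cells}}\ \sup|F|^2\ll P^{s}.
\end{equation}

We claim that a cell meets $\mathfrak m\lambda$ for at most one $\lambda$. Suppose that it contains $h\lambda$ and $h'\lambda'$, with $h,h'\in\mathfrak m$ and $\lambda\ne\lambda'$. Put $\mu=\lambda\lambda'^{-1}$. Then there is a $\beta\in L(k)$ with $\|\beta\|\ll R^{6\delta}$ and $\beta\equiv h\mu h'^{-1}$ modulo each place of $Q$. Writing $\pr$ for the orthogonal projection on $V_0$, we get
\[
\pr\circ\beta\equiv h\circ\pr\circ\mu\qquad\text{on }V_0^\perp .
\]

Since $\mu V_0\cap V_0=0$, the map $\pr\circ\mu:V_0^\perp\to V_0$ is surjective. Cramer's rule for a non-zero minor of size $4m$ gives a $k$-linear right inverse $M$ with $\|M\|\ll R^{32m\delta}$. The rational endomorphism $\eta=\pr\circ\beta\circ M$ of $V_0$ has height $\ll R^{38m\delta}$. It is congruent to $h$ at the places of $Q$ where $M$ is integral, and the product of the $q_v$ over the other places of $Q$ is at most $\|M\|$.

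The group $H$ is defined by equations of degree at most $2$, and $\eta$ satisfies them modulo an ideal of norm at least $P^s/X$. By the product formula and \eqref{sizes}, it satisfies them exactly, so $\eta\in H(k)$. But then $|\eta^{-1}h|\ll R^{71m\delta}$, which contradicts $h\in\mathfrak m$. This proves the claim.

The lemma follows from \eqref{cells}, since $|\Lambda|\gg R^{t-6}\gg P^{(4\dim H+2)s}$.
\end{proof}

\subsection{}
For $P$ large and $\lambda$ as in Lemma \ref{minor}, the contribution of $\mathcal Y$ dominates, and
\[
\int_{[H]}F(h\lambda)\psi^d(h)\,dh\neq0 .
\]
By \S\ref{twist}, this proves Theorem \ref{main}.

Let us deduce Corollary \ref{cor}. Part (1) follows from Schur's orthogonality relations. In part (2), the target is a semisimple unitary representation of $H(\AA)$, and it contains the image of $\pi$ as a subrepresentation. If this image were proper, it would be orthogonal to an irreducible $\tau$ with $\tau_\infty$ occurring in $\pi_\infty$. Part (1), applied to $\overline\tau$, rules this out.

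\section{Short averages of conjugates}\label{nof}

We now prove Proposition \ref{key}. No automorphic form appears in this section.

\subsection{}
We first lift orthogonal matrices, using extra coordinates. The exponent in the next lemma does not depend on the dimension, and this is essential.

\begin{lemm}\label{lift}
Let $M$ be an odd integer prime to $q$, and let $g\in\OO_b(\ZZ/M)$. There is a $\theta\in\OO_{2b+4b^2}(\QQ)$, whose denominator is a power of $q$ of size $O(M^4)$, and which is block diagonal modulo $M$ with first block $g$.
\end{lemm}

\begin{proof}
Lift $g$ to $\OO_b(\ZZ/M^2)$. Let $N$ be a power of $q$ with $bM^2\le N<qbM^2$, and let $X\equiv Ng$ modulo $M^2$ be an integer matrix with entries in $[0,M^2)$. The symmetric integer matrix $(N^2-{}^tXX)/M^2$ is diagonally dominant. Its quadratic form is thus a combination of squares $x_i^2$ and $(x_i\pm x_j)^2$, at most $b^2$ in number, with non-negative integer coefficients. By the four squares theorem, the matrix equals ${}^tYY$ for an integer matrix $Y$ with $4b^2$ rows.

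Then $f=N^{-1}(X,MY,0)$ is an isometric embedding of $\QQ^b$ in $\QQ^b\oplus\QQ^{4b^2}\oplus\QQ^b$. Let $f_0,f_1$ be the inclusions of the first and last summands. Two isometric embeddings $f',f''$ with orthogonal images are exchanged by the orthogonal matrix $\sigma(f',f'')=1-(f'-f'')\,{}^t(f'-f'')$. Take $\theta=\sigma(f,f_1)\sigma(f_1,f_0)$. It has denominator dividing $N^2$, and $\theta f_0=f\equiv f_0g$ modulo $M$.
\end{proof}

We call $\theta$ a \emph{lift} of $g$.

\subsection{}
Put
\[
e=4\ell,\qquad \nu=\lceil 2\cdot8^sB\rceil,\qquad b=32\nu^2e^2,\qquad B'=\nu^2 .
\]
We divide the coordinates of a space $\QQ^T$ into $s$ disjoint \emph{sectors}. Each sector consists of blocks $W_0,\dots,W_s$ of dimension $b$, with sum $W$, and auxiliary spaces $Z_0,\dots,Z_s$. The space $Z_0$ supplies the extra coordinates needed to apply Lemma \ref{lift} to $W$. For $i\ge1$, the space $Z_i$ supplies those needed for $W_i$. Put $n_0=\ell+2T$.

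Let $x_1,\dots,x_\ell$ be coordinates on $V_1$, and $d_1,\dots,d_4$ a $k$-basis of $D$. The map $\iota:V_1\to D^e$ given by $x\mapsto(d_\alpha x_i)_{\alpha,i}$ has the following property:
\begin{equation}\label{onto}
N\mapsto\iota^*N\iota\ \text{ maps }\ \mathrm M_e(k)\ \text{ onto }\ \End_D(V_1).
\end{equation}
Indeed, the forms $\overline{x}_i\overline{d}_\alpha d_\beta y_j$ span all sesquilinear forms on $V_1$. Property \eqref{onto} is unchanged when $\iota$ is composed with an automorphism.

By Lemma \ref{position}, we can choose a standard $D^T\subseteq V$ such that the projection of $V_1$ is given by such an $\iota$ on the first $e$ coordinates of $W$ in each sector, and is zero on all other coordinates. Enlarge $S$ so that \eqref{onto} holds modulo every place outside $S$.

In the $j$-th sector, choose independently:
\begin{itemize}
\item a lift $\theta$, acting on $W\oplus Z_0$, of a uniform element of $\OO(W)(\FF_{p_j})$;
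\item for $1\le i\le s$, a lift $\eta_i$, acting on $W_i\oplus Z_i$, of an element of $\OO(W_i)$ which is uniform modulo $p_j$ and, if $i\neq j$, trivial modulo $p_i$.
\end{itemize}
Let $\gamma$ be the product over all sectors of $\theta\eta_1\cdots\eta_s$. Matrices acting on disjoint sets of coordinates commute, and their denominators do not multiply. So $\gamma$ has denominator $\ll P^4P^8$. It lies in $\OO_T(\ZZ[1/q])$, hence in a fixed compact subset of $G_S$. This proves (1).

\subsection{}
Let $x\neq1$ in $\overline L$, and choose $j$ such that its component $x_j$ is non-trivial. From now on, $\theta$, $\eta_i$, $W_i$ and $Z_i$ refer to the $j$-th sector. For $I\subseteq\{1,\dots,s\}$ containing $j$, put $\eta_I=\prod_{i\in I}\eta_i$ and
\[
\Delta_I(w)=\max_{g\in\overline G}\big|\EE\,\langle\Rr(\eta_I^{-1}w\eta_I)\Rr(g)\xi,\Rr(g)\xi\rangle\big| .
\]
Say that $w\in\overline G$ is \emph{adapted to $I$} if $w_i=1$ for $i\notin I$, and $w$ fixes $Z_i$ pointwise for $i\in I$.

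Let $\Delta$ be the absolute value of the average in (2). Conditioning on the other sectors only replaces $\xi$ by a translate $\xi'$. For the operator $M=\EE\,\Rr(\theta^{-1}x\theta)$, the spectral theorem gives $|\langle M\xi',\xi'\rangle|^{2\nu}\ll\langle(M^*M)^\nu\xi',\xi'\rangle$ for every translate $\xi'$. Hence
\begin{equation}\label{first}
\Delta^{2\nu}\ll\EE\,\Delta_{\{1,\dots,s\}}(w),\qquad w=\prod_{a=1}^{2\nu}\theta_a^{-1}x^{(-1)^a}\theta_a ,
\end{equation}
where the $\theta_a$ are independent copies of $\theta$. This $w$ is adapted to $\{1,\dots,s\}$.

Suppose that $w$ is adapted to $I$, and let $i\in I$ with $i\ne j$. Put $I'=I\smallsetminus\{i\}$, and write $w=w_iw^\flat$, where $w^\flat$ has trivial $i$-th component. Modulo $p_i$, the element $\eta_i$ acts only on $Z_i$, so it commutes with $w_i$. Thus $\eta_I^{-1}w_i\eta_I$ does not depend on $\eta_i$. The Cauchy--Schwarz inequality, with the average over $\eta_i$ inside, removes this unitary factor. We obtain
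\begin{equation}\label{step}
\Delta_I(w)^2\ll\EE\,\Delta_{I'}(w'),\qquad w'=(\eta'^{-1}w^\flat\eta')^{-1}(\eta^{-1}w^\flat\eta),
\end{equation}
where $\eta,\eta'$ are independent copies of $\eta_i$. The element $w'$ is adapted to $I'$. After $s-1$ such steps,
\begin{equation}\label{iterated}
\Delta^{2^s\nu}\ll\EE\,\Delta_{\{j\}}(w)
\end{equation}
for a random $w$ adapted to $\{j\}$.

\subsection{}
We must check that this process rarely destroys the $j$-th component. In this paragraph we work modulo $p=p_j$. Let $\Pi_i$ be the orthogonal projection on $D\otimes W_i$, and put $\Pi_I=\Pi_0+\sum_{i\in I}\Pi_i$. Let $\jmath:V_1^{2\nu}\to V$ be the map whose components are the restrictions of the $\theta_a^{-1}$ to $V_1$.

\begin{lemm}\label{survive}
Outside an event of probability $O(P^{-\nu^2/4^s})$, the element $w$ of \eqref{iterated} satisfies $\Pi_jw\Pi_0\ne0$.
\end{lemm}

\begin{proof}
We have $\Pi_i\jmath=f_i\circ\iota^{\oplus2\nu}$, where $f_i:\FF_p^{2\nu e}\to W_i$ is obtained by projecting the first $e$ columns of the $\theta_a^{-1}$. By Lemma \ref{frames}(1), the map $f_i$ fails to be injective with probability $\ll p^{2\nu e^2+2\nu e-b}\le p^{-b/2}$. Assume that all the $f_i$ are injective. By \eqref{onto}, each $\Pi_i\jmath$ is then injective, and its adjoint is surjective.

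We claim that, at each stage, there are $Y^\pm\in\End_D(V_1^{2\nu})\simeq\mathrm M_{4\nu\ell}(\FF_p)$ with
\[
\Pi_I(w^{\pm1}-1)\Pi_I=\Pi_I\,\jmath\,Y^{\pm}\jmath^*\,\Pi_I .
\]
For the element of \eqref{first}, expand the product. The resulting $Y^\pm$ are block triangular, with diagonal blocks $x_j^{\pm1}-1\neq0$. They have rank at least $2\nu$.

Consider a step \eqref{step}, and put $u=\eta'\eta^{-1}$. The elements $\eta,\eta'$ act trivially on the image of $\Pi_{I'}$, and $w$ fixes $Z_i$. Therefore
\[
\Pi_{I'}(w'^{\pm1}-1)\Pi_{I'}=\Pi_{I'}w^{-1}\Pi_i\,(u^{\pm1}-1)\,\Pi_iw\Pi_{I'} .
\]
So the claim holds for $w'$, with $Y^\pm$ replaced by
\[
Y^-N^\pm Y^+,\qquad N^\pm=\jmath^*\Pi_i(u^{\pm1}-1)\Pi_i\jmath .
\]

The restriction of $u$ to $W_i$ is uniform and independent of the earlier choices. By Lemma \ref{frames}(2) and \eqref{onto}, each of $N^+$ and $N^-$ has bounded density with respect to the uniform measure. A uniform matrix with at least $\rho$ rows and $\rho$ columns has rank less than $\rho/2$ with probability $O(p^{-\rho^2/4})$. Hence, if $Y^\pm$ have rank at least $\rho$, the new matrices have rank at least $\rho/2$, except with probability $O(p^{-\rho^2/4})$.

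Starting from $\rho=2\nu$, we have $\rho\ge2^{2-s}\nu$ throughout. So, with the stated probability, the final $Y^+$ is non-zero. Then so is $\Pi_jw\Pi_0=\Pi_j\jmath\,Y^+\jmath^*\Pi_0$.
\end{proof}

\subsection{}
Finally, let $w$ be adapted to $\{j\}$, with $\Pi_jw\Pi_0\ne0$. Take a non-zero vector of $D\otimes W_j$ in the image of this map. Let $y\in W_j=\FF_p^b$ be one of its non-zero coordinates along a basis of $D$. Let $\mathcal C$ be the set of reflections of $W_j$ which move $y$. It has $\gg p^{b-1}$ elements, and $\sigma\in\mathcal C$ is determined by $\sigma y$. Since $\Pi_j\sigma w\sigma\Pi_0=\sigma\Pi_jw\Pi_0$, the conjugates $\sigma w\sigma$ are pairwise distinct.

The conjugate $\eta_j^{-1}w\eta_j$ depends only on the uniform element of $\OO_b(\FF_p)$ lifted by $\eta_j$. Write this element as $\sigma g$, with $\sigma\in\mathcal C$ and $g\in\OO_b(\FF_p)$ uniform and independent. One more application of the Cauchy--Schwarz inequality gives
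\[
\Delta_{\{j\}}(w)^2\ll\EE_{\sigma,\sigma'\in\mathcal C}\ \max_{g\in\overline G}|\langle\Rr(g^{-1}zg)\xi,\xi\rangle|,\qquad z=(\sigma'w\sigma')^{-1}\sigma w\sigma .
\]
The element $z$ is conjugate to a commutator of $w$ with $\sigma'\sigma$, and $\sigma'\sigma-1$ has rank at most $4$ on $V$. So $z$ is small unless $\sigma=\sigma'$. This gives $\Delta_{\{j\}}(w)^2\ll P^{1-b}+P^{-B'}$.

Together with \eqref{iterated} and Lemma \ref{survive}, we get $\Delta^{2^{s+1}\nu}\ll P^{-\nu^2/4^s}$. By the choice of $\nu$, this means $\Delta\ll P^{-B}$. Proposition \ref{key} is proved, and with it Theorem \ref{main}.

\section{Appendix}

Here is the elementary fact about random orthogonal matrices used in Lemma \ref{survive}. Densities are taken with respect to the uniform probability measure.

\begin{lemm}\label{frames}
Let $b\ge8e^2$, let $p$ be a large prime, and let $x_1,\dots,x_e\in\FF_p^b$ be linearly independent. Let $u$ be uniform in $\OO_b(\FF_p)$.
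\begin{enumerate}
\item The tuple $(ux_1,\dots,ux_e)$ has density $O(p^{e^2})$.
\item The matrix $(x_i\cdot ux_j)\in\mathrm M_e(\FF_p)$ has density $O(1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $y_1,\dots,y_e$ be independent uniform vectors. Consider the quantities $y_i\cdot y_j$ for $i\le j$, and $x_i\cdot y_j$. There are at most $2e^2$ of them. A non-trivial linear combination of them is either a non-zero linear form in the $y_j$, or has a quadratic part of rank at least $b$. Its normalized exponential sum is thus at most $p^{-b/2}$ in absolute value. So these quantities are jointly uniform, up to a factor $1+O(p^{2e^2-b/2})$. Also, the $y_j$ are linearly dependent with probability $O(p^{e-b})$.

By Witt's theorem, $(ux_j)$ has the law of $(y_j)$ conditioned to be linearly independent with the same Gram matrix as $(x_j)$. This event has probability $\asymp p^{-e(e+1)/2}$, which gives (1). Prescribing also the $x_i\cdot y_j$ leaves probability $O(p^{-e(e+1)/2-e^2})$, which gives (2).
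\end{proof}

\end{document}
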